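\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\SS{\mathbb{S}}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\ov{\overline}

\title{H\"older homeomorphisms between Brownian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, almost surely, there is an $\alpha$-H\"older homeomorphism from a Brownian sphere onto an independent copy, for every $\alpha<1$. For Brownian trees, the analogous statement is known to be false. More generally, the supremum of the H\"older exponents of homeomorphisms from a $\gamma$-Liouville quantum gravity sphere onto a $\gamma'$-Liouville quantum gravity sphere is $\min(1,d_\gamma/d_{\gamma'})$, where $d_\gamma$ is the Hausdorff dimension. Both results follow from a deterministic construction.
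\end{abstract}

\section{Introduction}

The Brownian sphere describes the large-scale geometry of uniform planar maps \cite{LG,Mie}. It is almost surely a geodesic space of Hausdorff dimension $4$, homeomorphic to the two-dimensional sphere \cite{LGP}. Two independent samples thus have the same topology and the same dimension, and one would like to know how regular a homeomorphism between them can be. This is a random instance of Gromov's H\"older equivalence problem \cite{Gro}.

The known results on questions of this type point towards rigidity. Budzinski and S\'enizergues \cite{BS} proved that, for some $\ve>0$, there is almost surely no $(1-\ve)$-H\"older homeomorphism between two independent Brownian trees. Troscheit \cite{Tro} showed that the Brownian sphere is not quasisymmetric to the round sphere, and Miller and Tian \cite{MT} recently showed that it is not quasisymmetric to an independent copy of itself. To our knowledge, it has remained open whether the theorem of \cite{BS} holds for the Brownian sphere. In the positive direction, the conformal parametrization is bi-H\"older \cite{MS2,DFGPS}, but this only yields exponents below $49-20\sqrt6\approx0.01$.

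We show that the Brownian sphere behaves in the opposite way to the Brownian tree. According to Theorem \ref{th-brownian}, \emph{if $X$ and $Y$ are two Brownian spheres, independent or not, then almost surely there is an $\alpha$-H\"older homeomorphism from $X$ onto $Y$ for every $\alpha<1$.} No exponent larger than $1$ is possible, since $X$ is geodesic. We also determine the optimal exponent between Liouville quantum gravity (LQG) spheres with arbitrary parameters $\gamma,\gamma'\in(0,2)$. By Theorem \ref{th-lqg}, it equals
$$\min\Big(1,\frac{d_\gamma}{d_{\gamma'}}\Big).$$
Both statements follow from Theorem \ref{th-det}, which is deterministic and makes separate assumptions on the two spaces.

Let us describe the construction. We cut the target into nested discs with short boundaries, and we find in the source a tree of nested, well separated squares. Squares are sent to discs, and the region between a square and its children is sent to the boundaries of the discs. The map on each such region is built afresh, so that distortion does not accumulate from one generation to the next. This map collapses open sets onto graphs, and much of the work goes into restoring injectivity. We stop after finitely many generations, read off how a fine grid of the source winds around the discs, and redraw this grid in the target with disjoint curves. Then we start again from the new grid. Curves running close to a given one may be much longer than it, and for this reason we measure them by their $p$-variation, with $p$ slightly larger than $1$.

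Several ingredients have a history. Separated Cantor sets were used by Keleti, M\'ath\'e and Zindulka \cite{KMZ} to produce surjections with optimal H\"older exponent. The recursive routing is related to the graph layouts of Leiserson \cite{Lei} and Valiant \cite{Val}, and Lemma \ref{cut} is a continuous form of the separator argument of Lipton and Tarjan \cite{LT}. Dyadic tilings adapted to a free field appear in \cite{DS}.

Two questions are not settled here. We do not decide whether the optimal exponent is attained, and in particular whether there is a Lipschitz homeomorphism between independent Brownian spheres. Moreover, we have no estimate for the inverses of our homeomorphisms, so that the two-sided version of the problem remains open.

Section \ref{sec-prelim} states our assumptions and the results that we use. Sections \ref{sec-target} and \ref{sec-source} deal with the target and the source respectively. The homeomorphism is constructed in Section \ref{sec-main}, and Section \ref{sec-lqg} treats the random spheres. One lemma is proved in the Appendix.

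\medskip
\noindent{\bf Main notation.}
\begin{itemize}\setlength{\itemsep}{0pt}
\item $d$, $D$ metrics of the source and of the target $Y=(\SS,D)$ (Sect.~2.1)
\item $\lambda(z,r)$ $d$-distance across a Euclidean annulus (Sect.~2.1)
\item $\|e\|_p$ $p$-variation of a curve $e$ in $Y$ (Sect.~2.2)
\item $G_w$ graph of the dyadic tiling at metric scale $w$ (Sect.~4)
\item $H_0\subset\cdots\subset H_k=H$ nested graphs in $Y$ (Sect.~5.2)
\item $S_F$ square of the source associated with a face $F$ (Sect.~5.2)
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

\subsection{Two classes of metrics}

Let $\SS$ be the unit sphere of $\mathbb R^3$. We write $|x-y|$ for the Euclidean distance and $B(z,r)$ for open Euclidean balls of $\SS$. All metrics on $\SS$ are assumed to induce the usual topology. The letters $c,C$ denote positive constants that may change from line to line. Given a metric $d$, set
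$$\lambda(z,r):=\inf\{d(x,y):x\in B(z,r),\ y\notin B(z,2r)\}.$$

\noindent{\bf Definition.} Let $a,b>0$. The metric $d$ is \emph{$(a,b)$-regular} if each of the following holds for all $z\in\SS$ and all $r$ below a threshold, which may depend on $\ve$ and $\theta$ but not on $z$.
\begin{itemize}
\item[(R1)] For some $A\geq1$, we have $r^A\leq\lambda(z,r)\leq r^{1/A}$.
\item[(R2)] For every $\ve>0$ there is $\theta>0$ such that $r^\ve\leq\lambda(z',r')/\lambda(z,r)\leq r^{-\ve}$ whenever $|z-z'|\leq r$ and $r^{1+\theta}\leq r'\leq r$.
\item[(R3)] For every $\ve>0$, there is a Jordan curve in $B(z,2r)$ that surrounds $B(z,r)$ and has $d$-diameter at most $r^{-\ve}\lambda(z,r)$.
\item[(R4)] For all $\ve,\theta>0$ and $K\in[r^{-\theta},r^{-1}]$, the ball $B(z,r)$ contains at least $K^{a-\ve}$ points $z_i$, at mutual Euclidean distances at least $r/K$, such that $\lambda(z_i,r/K)\geq K^{-b-\ve}\lambda(z,r)$.
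\end{itemize}

We use (R2) in the following form. For every $\ve>0$ there is $\theta_0>0$ such that, for all small $w$,
\begin{equation}\label{compare}
\lambda(z',r')\geq w^\ve\lambda(z,r)\quad\hbox{if } r,r'\in[w^{4A},w^{1/(2A)}]\ \hbox{ and }\ \max\Big(\frac r{r'},\frac{r'}r,\frac{|z-z'|}r\Big)\leq w^{-\theta_0}.
\end{equation}
To see this, compare both $\lambda(z',r')$ and $\lambda(z,r)$ with $\lambda(z,w^{-\theta_0}r)$. In particular, bounded changes of $r$ and displacements of order $r$ only modify $\lambda$ by a factor $w^{o(1)}$.

\medskip
\noindent{\bf Definition.} Let $t\geq1$. A metric $D$ on $\SS$ is \emph{$t$-tame} if it is geodesic and if, for every $\ve>0$, there is $C$ such that, for $0<r\leq R$, any $r$-separated set of diameter at most $R$ has at most $C(1\vee r^{-\ve})(R/r)^t$ points.

\medskip
In Sections \ref{sec-target} to \ref{sec-main}, $d$ is $(a,b)$-regular, $D$ is $t$-tame, and $Y=(\SS,D)$.

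\subsection{Graphs and $p$-variation}

For $p>1$ and a curve $e$ in $Y$, set $\|e\|_p:=\sup(\sum_iD(e(t_i),e(t_{i+1}))^p)^{1/p}$, where the supremum is over all subdivisions. This quantity is subadditive under concatenation, and lies between the diameter and the length of $e$. If it is finite, the function $u\mapsto\|e_{|[0,u]}\|_p^p$ is continuous, and its increment over $[u,v]$ is at least $\|e_{|[u,v]}\|_p^p$ \cite[Chapter 5]{FV}.

Graphs are finite, connected and embedded, and may have loops and multiple edges. A graph in $Y$ is called rectifiable if its edges are. We use two standard consequences of the Jordan--Schoenflies theorem \cite{MoT}. First, an isomorphism of graphs that preserves the cyclic orders at the vertices is induced by an orientation-preserving homeomorphism of the spheres. Second, each face $F$ is parametrized by a continuous map $\pi_F$ from the closed unit disc onto $\ov F$, which is a homeomorphism from the open disc onto $F$ and traces the boundary walk of $F$ on the circle. The fibers of $\pi_F$ are finite, so compactness gives:
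\begin{equation}\label{light}
\hbox{connected subsets of the closed disc whose images have small diameter are uniformly small.}
\end{equation}
We view paths in $F$ as paths in the disc. A \emph{cross-cut} is an arc of the closed disc that meets the circle exactly at its two ends.

\begin{lemma}\label{homotopy}
{\rm(i)} In a finite metric graph, a null-homotopic $L$-Lipschitz loop, defined on the boundary of the unit square, has a $CL$-Lipschitz extension to the square. Two $L$-Lipschitz loops that are freely homotopic and not null-homotopic are joined by a $CL$-Lipschitz homotopy. Here $C$ is universal.

{\rm(ii)} Consider a graph in the closed disc that contains the boundary circle. Its faces can be numbered $F_1,\ldots,F_m$ so that the boundary circle is homotopic in the graph to a product of based loops $g_1\cdots g_m$, where $g_i$ is freely homotopic to the boundary walk of $F_i$ and traverses each edge at most six times.
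\end{lemma}

\proof (i) Lift to the universal cover, which is a tree. In the first case, cone off the lifted loop along geodesics. In the second case, choose lifts that are equivariant under the same translation. Both meet its axis in every period, so they can be chosen within distance $CL$ of each other. Then interpolate along geodesics.

(ii) This is van Kampen's lemma. If the outer boundary walk is $uev$, and the edge $e$ borders a face with boundary walk $eb^{-1}$, then $uev$ is homotopic to $(ueb^{-1}u^{-1})(ubv)$. The walk $ubv$ is the outer boundary walk once $e$ is deleted. Repeat until a tree is left. \endproof

\subsection{Liouville quantum gravity}\label{sec-facts}

Let $\gamma\in(0,2)$, and let $h$ be a whole-plane Gaussian free field with circle averages $h_r(z)$, normalized by $h_1(0)=0$. We write $\mu_h$ for the $\gamma$-LQG measure \cite{DS} and $D_h$ for the $\gamma$-LQG metric \cite{GM}. The latter is a length metric, locally determined by $h$ and conformally covariant \cite{GM2}, with Hausdorff dimension $d_\gamma$ \cite{GP}. Adding a continuous function to $h$ changes $\mu_h$ and $D_h$ locally by bounded factors. Set $Q=2/\gamma+\gamma/2>2$ and $\xi=\gamma/d_\gamma$. We need the following results.
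\begin{itemize}
\item[(F1)] \cite[Proposition 3.1]{DFGPS} Let $K_1,K_2$ be disjoint continua, not reduced to points, in a connected open set $U$. The probability that the $D_h$-distance between $rK_1$ and $rK_2$ inside $rU$ differs from $r^{\xi Q}e^{\xi h_r(0)}$ by a factor larger than $M$ decays faster than any power of $M$, uniformly in $r$.
\item[(F2)] \cite[Theorem 1.1]{AFS} Almost surely, the $\mu_h$-volume of a $D_h$-ball of radius $r$ is $r^{d_\gamma+o(1)}$ as $r\to0$, uniformly over centers in a compact set.
\item[(F3)] \cite{HMP} For a zero-boundary field, the set of points $z$ where $h_r(z)/\log(1/r)\to\gamma$ almost surely has Hausdorff dimension $2-\gamma^2/2$ in every open subset of the domain.
\item[(F4)] \cite{AHS} The unit-area $\gamma$-LQG sphere has a parametrization by $\SS$ with the following property. Up to an absolutely continuous change of measure and a random additive constant, its field is a Gaussian free field plus a function that is continuous except for three singularities $\gamma\log|\cdot-x_i|^{-1}$.
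\item[(F5)] \cite{MS1,MS2,GM} For $\gamma=\sqrt{8/3}$, this sphere is isometric to the Brownian sphere, up to a deterministic scaling factor.
\end{itemize}

\section{Drawing graphs in the target}\label{sec-target}

Let $H$ be a rectifiable graph in $Y$ with at least one edge, and let $F$ be a face of $H$. Set $\rho(x)=D(x,H)$. A \emph{ray} from $x\in F$ is a geodesic of length $\rho(x)$ from $x$ to $H$. It stays in $F$ until its last point. By \eqref{light}, its lift to the disc ends at a point of the circle, which we call its \emph{foot}.

\begin{lemma}\label{parallel}
Let $I$ be a proper closed arc of the circle, not reduced to a point, and let $\eta>0$. There is a rectifiable cross-cut $e$ of $F$, whose ends are within $\eta$ of those of $I$, such that $\|e\|_p\leq\|\pi_{F|I}\|_p+\eta$.
\end{lemma}

The proof is given in the Appendix. For the next lemma, suppose that $H$ carries a finite nonatomic measure $\tau$. Whenever a rectifiable arc is added to $H$, we extend $\tau$ to it as the $D$-length. The \emph{perimeter} of a face is the $\tau$-length of its boundary walk.

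\begin{lemma}\label{cut}
Let $0<r\leq R$. Suppose that $F$ has perimeter at most $R$, and that its $r$-separated subsets have at most $M$ points. By adding at most $C(M+R/r)$ rectifiable edges, one can cut $F$ into at most $C(M+R/r)$ faces, each of which has perimeter at most $60r$ and lies within distance $r$ of its boundary.
\end{lemma}

\proof As long as $\rho>r$ somewhere in $F$, choose a point with $\rho=r$, add a ray from this point to the graph, and update $\rho$. The chosen points are $r$-separated, so this stops after at most $M$ steps. We still have one face, with perimeter at most $R+2Mr$, and now $\rho\leq r$ on it.

Next consider a face with perimeter $P>60r$. Divide the circle into three arcs $I_1,I_2,I_3$ of $\tau$-length $P/3$. Let $E_i$ be the closure in the disc of the set of points having a ray with foot in $I_i$. The sets $E_i$ cover the disc, and $E_i\supset I_i$ by \eqref{light}. By the Knaster--Kuratowski--Mazurkiewicz lemma they have a common point. This point is not on the circle, again by \eqref{light}. Hence it is joined to each $I_i$ by a path of length at most $3r/2$ in the face. The three feet divide the circle into three gaps of $\tau$-length at most $2P/3$, and the largest one has $\tau$-length at least $P/3$. We get a cross-cut of length at most $3r$, which produces two faces with perimeters at least $P/3$ and total perimeter at most $P+6r$.

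Repeat this as long as possible. If $n\geq2$ faces have been produced, they all have perimeter at least $20r$, so that $20rn\leq R+2Mr+6rn$. The lemma follows. \endproof

We can now redraw any graph of degree at most three along $H$. Consider, in another copy of $\SS$, a graph $H^*$ that is isomorphic to the dual of $H$, with the same cyclic orders. Write $e^*$ for the edge dual to $e$, and $F_v$ for the face of $H^*$ dual to a vertex $v$ of $H$.

\begin{proposition}\label{draw}
Let $G$ be a $2$-connected graph in $\SS$ with degrees at most three. Suppose that $G$ and $H^*$ are piecewise linear, in general position and not disjoint. Let $n(u,e)$ be the number of crossings of an edge $u$ of $G$ with $e^*$. For every $\eta>0$, there is a homeomorphism $g:\SS\to Y$ such that:
\begin{itemize}
\item[\rm(i)] for each edge $u$ of $G$, $g(u)$ is rectifiable and $\|g(u)\|_p\leq\eta+\sum_e n(u,e)\|e\|_p$;
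\item[\rm(ii)] for each $v$, $g(\ov F_v)$ is contained in the union of the closed faces of $H$ incident to $v$.
\end{itemize}
\end{proposition}

\proof Removing a thin neighborhood of $H^*$ leaves a closed disc $\Delta_v$ in each face $F_v$. Outside these discs, $G$ consists of disjoint arcs, each crossing one edge of $H^*$ once. We call them \emph{strands}. Add one more strand across each edge $e^*$. Inside $\Delta_v$, join the ends of the new strands to a common point by otherwise disjoint arcs, in general position with respect to $G$. This gives a copy $\wt H$ of $H$.

Wherever two of the three families $G$, $\wt H$, $(\partial\Delta_v)$ cross, deform the one that comes later in this list so that it runs along the other for a short while. The union $\Gamma$ of the three families is then a graph whose vertices have degree at most three, except possibly those of $\wt H$. An edge of $\Gamma$ is either a strand or lies in one of the discs, in which case we call it \emph{inner}.

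We build a copy of $\Gamma$ in $Y$ with the same cyclic orders. Fix $\eta'>0$, and identify $\wt H$ with $H$ in such a way that its inner edges have total length less than $\eta'$. Then add the following arcs, one at a time:
\begin{enumerate}
\item the arcs of the circles $\partial\Delta_v$ that are not in $\wt H$;
\item the strands of $G$, those across $e^*$ being taken outwards from the strand of $\wt H$;
\item the rest of $G$, by an ear decomposition, which exists because $G$ is $2$-connected.
\end{enumerate}
Each of these arcs is a cross-cut of a face of the current graph, and its ends are interior points of current edges. One of the two boundary arcs between its ends consists of inner edges, together with one strand across the same $e^*$ in case 2. We draw the new arc by applying Lemma \ref{parallel} to this boundary arc, with error $\eta'$. A small displacement of its ends does not affect the isomorphism class of the graph.

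By induction, inner edges have $p$-variation at most $C_\Gamma\eta'$, and strands across $e^*$ have $p$-variation at most $\|e\|_p+C_\Gamma\eta'$, where $C_\Gamma$ depends only on $\Gamma$. Let $g$ be a homeomorphism that maps $\Gamma$ to its copy. Then (i) holds if $\eta'$ is small. Property (ii) holds because $g(\wt H)=H$, and $\ov F_v$ meets only those edges of $\wt H$ that are incident to $v$. \endproof

\section{Dyadic tilings of the source}\label{sec-source}

Identify $\SS$ with the boundary of a unit cube by radial projection, which is bi-Lipschitz. Squares, segments and angles refer to the cube. A dyadic square $S$ of generation $n$ has side $|S|=2^{-n}$. We write $z_S$ for its center and $\lambda(S)=\lambda(z_S,|S|)$. Fix $n_0$ such that (R1) holds for $r\leq2^{-n_0}$.

Let $w>0$ be small. Squares of generation at most $n_0$ are called \emph{open}. Inductively, a square $S$ of later generation is open if $\lambda(S)>w$ and all squares of the previous generation that meet $S$ are open. A \emph{tile} is a square that is not open but whose parent is open.

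\begin{lemma}\label{tiles}
The tiles cover $\SS$, have disjoint interiors, and satisfy:
\begin{itemize}
\item[\rm(i)] $w^A/2\leq|T|\leq w^{1/A}$, and $\lambda(S)>w$ for every strict ancestor $S$ of $T$ of generation larger than $n_0$;
\item[\rm(ii)] the sides of two tiles that meet differ by a factor at most $2$;
\item[\rm(iii)] for each tile $T$ there is a square $P$ with $|T|\leq|P|\leq w^{1/A}$ and $\lambda(P)\leq w$, at distance at most $C|P|$ from $T$.
\end{itemize}
\end{lemma}

\proof Ancestors of open squares are open. By (R1), squares with side larger than $w^{1/A}$ are open, and open squares have side larger than $w^A$. This gives the first assertion and (i). If $T$ has generation $n$, all squares of generation $n-2$ that meet its parent are open. They cannot be contained in a tile, which gives (ii). Finally, a square that is not open either satisfies $\lambda\leq w$, or meets a square of the previous generation that is not open. Iterating from $T$ gives (iii). \endproof

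The union of the boundaries of the tiles has vertices of degree at most four. We split each vertex of degree four into two vertices of degree three joined by a short segment. This is done in a fixed piecewise linear way, within one tenth of the smallest adjacent side. We call $G_w$ the resulting graph, and \emph{cells} its closed faces. Each cell is a Jordan domain which agrees with its tile away from the corners. In particular, $G_w$ is $2$-connected.

By (ii), only finitely many local configurations occur up to scaling. Hence a cell has boundedly many edges, each made of boundedly many segments. The cell of $T$ is at distance at least $c|T|$ from all cells that do not meet it. Moreover, the union $U$ of the cells containing a given point is a closed disc, and, if $T$ is one of the corresponding tiles,
\begin{equation}\label{star}
\hbox{the $c|T|$-neighborhood of $U$ lies in an open disc that meets only cells intersecting $U$.}
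\end{equation}

\section{Constructing the homeomorphism}\label{sec-main}

\subsection{The induction}

\begin{theorem}\label{th-det}
Let $d$ be an $(a,b)$-regular metric and let $D$ be a $t$-tame metric on $\SS$. For every $\alpha<\alpha_*:=\min(1,a/(bt))$, there is an $\alpha$-H\"older homeomorphism from $(\SS,d)$ onto $(\SS,D)$.
\end{theorem}

Given $p>1$, we say that a homeomorphism $f:\SS\to Y$ is \emph{$(w,\delta)$-admissible} if the image of every edge of $G_w$ is rectifiable with $p$-variation at most $\delta$, and the image of every cell has diameter at most $\delta$.

\begin{proposition}\label{step}
Let $0<\alpha<\alpha_*$ and $0<s<1\wedge b$. There is $p>1$ such that the following holds for all small $w$. If $\delta\geq w$ and $f$ is $(w,\delta)$-admissible, there is a $(w^{1+s},\delta w^{\alpha s})$-admissible homeomorphism $f'$ such that, for every $x$, the points $x$ and $f^{-1}(f'(x))$ are joined by a chain of three cells of $G_w$.
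\end{proposition}

\proof[Proof of Theorem \ref{th-det}] Let $\alpha,s,p$ be as in the proposition, and let $w_0$ be small. We first draw $G_{w_0}$ in $Y$ with rectifiable edges. Lemma \ref{parallel}, applied to a geodesic segment, gives a rectifiable Jordan curve, and the same lemma allows us to add the rest of $G_{w_0}$ ear by ear. We obtain a homeomorphism $f_0$ which is $(w_0,\delta_0)$-admissible for some $\delta_0\geq1$.

Set $w_n=w_0^{(1+s)^n}$ and $\delta_n=\delta_0(w_n/w_0)^\alpha\geq w_n$. The proposition gives $(w_n,\delta_n)$-admissible homeomorphisms $f_n$ such that
$$\sup_xD(f_n(x),f_{n+1}(x))\leq3\delta_n,\qquad\sup_y|f_n^{-1}(y)-f_{n+1}^{-1}(y)|\leq Cw_n^{1/A}.$$
Both $(f_n)$ and $(f_n^{-1})$ converge uniformly, so the limit $f$ of $(f_n)$ is a homeomorphism.

Let $x$ belong to the cell of a tile $T$ of $G_{w_n}$. By Lemma \ref{tiles}(i) and \eqref{compare}, we have $\lambda(x,c|T|)\geq w_n^{1+s}$. Thus, if $d(x,x')<w_{n+1}$, then $|x-x'|<2c|T|$, and $x,x'$ belong to cells that meet, provided $c$ is small. In that case
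$$D(f(x),f(x'))\leq2\delta_n+6\sum_{m\geq n}\delta_m\leq Cw_n^\alpha.$$
Choosing $n$ with $w_{n+2}\leq d(x,x')<w_{n+1}$, we see that $f$ is H\"older with exponent $\alpha/(1+s)^2$. This exponent can be made arbitrarily close to $\alpha_*$. \endproof

\subsection{Proof of Proposition \ref{step}}

Choose $\beta\in(\alpha,1)$, $a'<a$ and $b'>b$ with $\beta b't<a'$. Then choose $\ve>0$ with $\beta(s-4\ve)>\alpha s$, and let $\theta_0$ be as in \eqref{compare}. We will take $\theta<\theta_0/10$ small, then $p$ close to $1$, and finally $w$ small. Let $K$ be the power of $2$ in $[w^{-\theta},2w^{-\theta})$. In expressions $K^C$, the exponent depends only on $a'$ and $b'$. Set
$$w'=w^{1+s},\quad N=\lceil K^{a'}\rceil,\quad\kappa=w^{-(a+2)(1-1/p)},$$
and, with a new meaning for $w_j$ and $\delta_j$,
$$w_j=wK^{-b'j},\quad\delta_j=\delta K^{-\beta b'j},\quad L_j=w^{4\ve}\,w_j/w'.$$
Let $k$ be the largest integer with $L_k\geq1$. Then $k$ is bounded as $w\to0$, $k\geq2$ if $\theta$ is small, and
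\begin{equation}\label{deltak}
K^k\leq w^{-1},\qquad L_k<K^{b'},\qquad\delta w\leq\delta_k\leq K^{b'}\delta\,w^{\beta(s-4\ve)}.
\end{equation}
We write $G=G_w$ and $G'=G_{w'}$, and we orient $Y$ by means of $f$.

\paragraph{Step 1. Nested faces in the target.}
Let $H_0=f(G)$. On each edge of $H_0$, let $\tau$ be the measure of total mass $\delta$ proportional to the increments of $u\mapsto\|e_{|[0,u]}\|_p^p$. Every subarc $e$ of such an edge satisfies $\|e\|_p\leq\delta^{1-1/p}\tau(e)^{1/p}$. We obtain $H_{j+1}$ from $H_j$, for $j<k$, by applying Lemma \ref{cut} with $r=\delta_{j+1}$ in every face. For an edge $e$ of any of these graphs,
\begin{equation}\label{ell}
\|e\|_p\leq\kappa\,\ell(e),\qquad\hbox{where }\ell(e):=\tau(e)+\delta w^{a+2}.
\end{equation}

We claim that the faces of $H_j$ have perimeter at most $C\delta_j$ and diameter at most $C\kappa\delta_j$, and that each of them is cut into at most $N$ faces by at most $N$ new edges. The bounds on perimeter and diameter hold for $j=0$. If they hold for $j$, then tameness and the bound $\delta_{j+1}\geq w^2$ show that the quantity $C(M+R/r)$ of Lemma \ref{cut} is at most
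$$w^{-o(1)}\,\kappa^tK^{\beta b't}.$$
This is smaller than $N$ when $p$ is close to $1$, since $\beta b't<a'$. It follows that the image of each cell of $G$ contains at most $CN^k\leq w^{-a-1}$ edges of $H_{j+1}$. The terms $\delta w^{a+2}$ in \eqref{ell} therefore add at most $2\delta w\leq2\delta_k$ to any perimeter. Thus a face of $H_{j+1}$ has a boundary of diameter at most $\kappa(60\delta_{j+1}+2\delta_k)$, and lies within $\delta_{j+1}$ of it. This proves the claim.

From now on, we view $H:=H_k$ as a metric graph with edge lengths $\ell$. The boundary walk of a face of $H_j$ has $\ell$-length at most $C\delta_j$.

\paragraph{Step 2. Nested squares in the source.}
With each face $F$ of $H_j$ we associate a dyadic square $S_F$. If $F$ is contained in the image of the cell of a tile $T$, we will have
\begin{equation}\label{squares}
|S_F|=r_j:=K^{-j}|T|/4,\qquad\lambda(S_F)\geq w^\ve w_j.
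\end{equation}
Note that $r_j$ depends on $T$, and changes by a factor at most $2$ between neighboring tiles.

For $j=0$, take a square of side $|T|/4$ that has $z_T$ as a corner. Then \eqref{squares} follows from \eqref{compare} and Lemma \ref{tiles}(i). Suppose that $S_F$ has been defined for a face of $H_j$, with $j<k$. Let $S_F^-$ be the concentric square of side $3r_j/4$. Apply (R4) to the ball of radius $cr_j$ around the center of $S_F$, with ratio $cK$. Using \eqref{compare}, we find $N$ dyadic squares $S\subset S_F^-$ of side $r_{j+1}$ with $\lambda(S)\geq K^{-b'}\lambda(S_F)$.

Let $F_1,\ldots,F_m$, with $m\leq N$, be the faces of $H_{j+1}$ in $F$, numbered as in Lemma \ref{homotopy}(ii). Keep $m$ of the above squares. From their centers, draw parallel half-lines in a generic direction. The positively oriented boundary of $S_F^-$ crosses each half-line once, and we call the squares $S_{F_1},\ldots,S_{F_m}$ in the order of these crossings.

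The \emph{level} of a point $x$ is the largest $j$ such that $x\in S_F$ for a face $F$ of $H_j$, and is $0$ if there is no such $j$. Points of level $j$ are at distance at least $cr_{j+1}$ from points of level $j+2$ or more. If $x$ has level $j$, then
\begin{equation}\label{noneck}
\lambda(z,r)\geq w^{2\ve}w_j\qquad\hbox{whenever }K^{-4}r_j\leq r\leq w^{1/A}\hbox{ and }|z-x|\leq4Kr.
\end{equation}
Indeed, consider the squares of \eqref{squares} of level at most $j$ that contain $x$, the square of level $0$ in the same cell, and the strict ancestors of $T$ of side at most $2w^{1/A}$. All satisfy $\lambda\geq w^\ve w_j$. Apply \eqref{compare} to the one whose side is closest to $r$.

Set $\sigma_j=K^{-3}r_j$, and let $d'$ be the path metric on $G'$ for which all edges have length $1$.

\begin{lemma}\label{cross}
Let $x$ have level $j$. The cells of $G'$ that meet $\ov B(x,2\sigma_j)$ have Euclidean diameter at most $C\sigma_j/K$. Any path in $G'$ from $B(x,\sigma_j)$ to the complement of $B(x,2\sigma_j)$ has $d'$-length at least $L_j$.
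\end{lemma}

\proof By Lemma \ref{tiles}(iii), such a cell is contained in $B(z_P,C|P|)$ for a square $P$ with $\lambda(P)\leq w'$. If $|P|\geq\sigma_j/K$, then \eqref{noneck} gives $\lambda(P)\geq w^{2\ve}w_j>w'$, which is absurd. This proves the first assertion. By (R3) and \eqref{compare}, the cell is then contained in a closed Jordan disc of Euclidean diameter at most $C\sigma_j/K$, whose boundary has $d$-diameter at most $w^{-\ve}w'$.

Stop the path when it exits $B(x,2\sigma_j)$, and suppose that it uses $n$ edges. It is covered by $n$ discs as above, of which we keep those that are maximal for inclusion. If two of them meet, so do their boundaries. The union of the boundaries is therefore connected. It has $d$-diameter at most $nw^{-\ve}w'$, and contains two points $y,y'$ with $|y-y'|\geq\sigma_j/2$. By \eqref{noneck}, $d(y,y')\geq\lambda(y,\sigma_j/4)\geq w^{2\ve}w_j$. Hence $n\geq w^{-\ve}L_j\geq L_j+2$. \endproof

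\paragraph{Step 3. A map onto $H$.}
For each face $F$ of $H$, choose a \emph{puncture} $z_F\notin G'$ within $\sigma_k$ of the center of $S_F$. By Lemma \ref{cross}, distinct punctures lie in distinct cells of $G'$. We define a continuous map $\varphi_0$, from the complement of the punctures into $H$, with the following properties.
\begin{itemize}
\item[(a)] Each cell of $G$ is mapped into its image under $f$.
\item[(b)] If $F$ is a face of $H$, then, on $S_F^-$, $\varphi_0$ is the boundary walk of $F$, parametrized at constant speed by the angle around $z_F$.
\item[(c)] Outside the squares in (b), $\varphi_0$ is locally Lipschitz for the Euclidean metric, with constant $K^C\delta_j/r_j$ at points of level $j$.
\end{itemize}

Map each edge $u$ of $G$ onto $f(u)$ at constant speed. Next let $F$ be a face of $H_j$, with $j<k$. Let $g_1,\ldots,g_m$ be the loops given by Lemma \ref{homotopy}(ii), which have $\ell$-length at most $CN\delta_j$. Consider the dyadic grid of mesh $r_{j+1}$ in $S_F^-$. Send all its vertices to the base point of the loops $g_i$. Send each of its edges, at constant speed, to the product of the $g_i^{\pm1}$ corresponding to the half-lines that it crosses, in the order and with the signs of the crossings. This product has length at most $CN^2\delta_j$.

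The boundary of $S_{F_i}$ is sent to a loop freely homotopic to $g_i$. The boundary of any other square of the grid is sent to a null-homotopic loop, and we fill it using Lemma \ref{homotopy}(i). The boundary of $S_F^-$ is sent to $g_1\cdots g_m$, which is freely homotopic to the boundary walk of $F$.

It remains to define $\varphi_0$ on an annulus around each $S_F^-$. Its outer boundary is $\partial S_F$ if $j\geq1$, and the boundary of the cell if $j=0$. Both boundary loops are freely homotopic to the boundary walk of $F$. This walk is not null-homotopic in the part of $H$ contained in the image of the cell, since it winds around the points of $F$. We apply Lemma \ref{homotopy}(i) in this subgraph, and (a)--(c) follow.

\paragraph{Step 4. Spreading the map over the fine grid.}
The map $\varphi_0$ is Lipschitz for the Euclidean metric, and we need a bound in terms of $d'$. In each cell of $G$, and for each $j\leq k$, choose a maximal $\sigma_j$-separated set of points of level $j$. For such a point $z$, and for $x\in G'$, set
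$$\chi_z(x)=\Big(1-\frac{d'(x,G'\cap B(z,\sigma_j))}{L_j}\Big)^+,\qquad a_z(x)=\begin{cases}z&\hbox{if }j<k,\\ x&\hbox{if }j=k.\end{cases}$$
By Lemma \ref{cross}, $\chi_z$ vanishes outside $B(z,2\sigma_j)$. Also $\sum_z\chi_z\geq1$. Let $\psi(x)$ be the radial projection on $\SS$ of the barycenter $\sum_z\chi_z(x)a_z(x)/\sum_z\chi_z(x)$.

If $x$ has level $j$, only boundedly many $z$ contribute, and their levels differ from $j$ by at most one. Hence
\begin{equation}\label{psi}
|\psi(x)-x|\leq CK\sigma_j=CK^{-2}r_j,
\end{equation}
and the level of $\psi(x)$ also differs from $j$ by at most one. Moreover, $\psi(x)=x$ within distance $cr_k$ of the squares in (b). Consequently $\psi$ is homotopic to the inclusion of $G'$ in the complement of the punctures.

The function $\chi_z$ is $1/L_j$-Lipschitz for $d'$ when $z$ has level $j$. The moving points $a_z(x)=x$ have speed at most $\sigma_k\leq K^{b'}\sigma_k/L_k$, by Lemma \ref{cross} and \eqref{deltak}. So $\psi$ has speed at most $K^C\sigma_j/L_j$ at points of level $j$. Set $\varphi=\varphi_0\circ\psi$. Outside the squares in (b), its speed is at most
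$$K^C\,\frac{\delta_j}{L_j}\leq K^C\,\frac{\delta_k}{L_k}\leq K^C\delta_k,$$
where the first inequality holds because $\beta<1$. Inside these squares, a segment subtends an angle less than $\pi$ at the puncture. We conclude that \emph{the image under $\varphi$ of each edge of $G'$ has $\ell$-length at most $K^C\delta_k$}.

\paragraph{Step 5. Drawing the dual of $H$ in the source.}
By a homotopy, move the image of each vertex of $G'$ to an end of the edge of $H$ containing it, and replace the image of each edge $u$ of $G'$ by a reduced edge path. We view this path as a word $W_u$ in the oriented edges of $H$. Since edges of $H$ have length at most $C\delta_k$, its $\ell$-length is still at most $K^C\delta_k$. The word read around a cell of $G'$ is trivial if the cell contains no puncture. It is conjugate to the boundary walk of $F$ if the cell contains $z_F$.

Mark one point on $u$ for each letter of $W_u$, in order. On a small circle around $z_F$, mark one point for each letter of the boundary walk of $F$. In a cell without puncture, the successive cancellations in the boundary word pair the marked points in a noncrossing way, and we join them by disjoint chords. In a punctured cell, we do the same for the cancellations that make the two words cyclically reduced. The reduced words agree up to rotation, and we join their letters by disjoint chords across the annulus.

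We obtain disjoint curves, each labeled by one edge of $H$. Each edge $e$ occurs exactly twice in the boundary walks. There is therefore exactly one arc labeled $e$, and it joins the two corresponding marked points on the small circles. Discard the closed curves, and extend the arcs radially to the punctures. The resulting graph $H^*$ has the same incidences and cyclic orders as the dual of $H$. With the notation of Proposition \ref{draw},
\begin{equation}\label{congestion}
\sum_en(u,e)\,\ell(e)\leq K^C\delta_k\qquad\hbox{for every edge $u$ of }G'.
\end{equation}

We also need to locate the faces of $H^*$. Let $v$ be a vertex of $H$, and let $U$ be the union of the cells of $G$ that contain $f^{-1}(v)$. If $e$ is incident to $v$, then $e^*$ only visits cells of $G'$ whose boundary word contains $e$, or whose puncture corresponds to a face along $e$. By (a), \eqref{psi} and Lemma \ref{cross}, it follows that $\partial F_v$ lies within distance $CK^{-2}|T|$ of $U$, where $T$ is one of the tiles forming $U$. So $\partial F_v$ is contained in the open disc of \eqref{star}. The complement of this disc is connected and contains punctures, hence it does not meet $F_v$. Therefore
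\begin{equation}\label{local}
\ov F_v\hbox{ meets only cells of $G$ that intersect }U.
\end{equation}

\paragraph{Step 6. Conclusion.}
Let $f'$ be the homeomorphism given by Proposition \ref{draw} for $G'$ and $H^*$, with $\eta=\delta_k$. By \eqref{ell} and \eqref{congestion}, the image of each edge of $G'$ is rectifiable, with $p$-variation at most $\kappa K^C\delta_k$.

Consider a cell of $G'$, and let $E$ be the set of edges $e$ such that $e^*$ meets it. Such an arc $e^*$ crosses the boundary of the cell or ends at its puncture. Hence $E$ has total $\ell$-length at most $K^C\delta_k$. The vertices $v$ such that $\ov F_v$ meets the cell are connected to each other by edges of $E$. By \eqref{ell}, they form a set of diameter at most $\kappa K^C\delta_k$. By Proposition \ref{draw}(ii) and Step 1, the image of the cell is within distance $C\kappa\delta_k$ of this set.

Thus $f'$ is $(w',\kappa K^C\delta_k)$-admissible. By \eqref{deltak},
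$$\kappa K^C\delta_k\leq\kappa K^C\,\delta\,w^{\beta(s-4\ve)}\leq\delta w^{\alpha s},$$
provided that $\theta$ is small and $p$ is close to $1$, because $\beta(s-4\ve)>\alpha s$.

Finally, let $x\in\ov F_v$. By \eqref{local}, $x$ lies in a cell of $G$ that meets a cell containing $f^{-1}(v)$. By Proposition \ref{draw}(ii), $f^{-1}(f'(x))$ lies in a cell containing $f^{-1}(v)$. This gives the required chain and completes the proof of Proposition \ref{step}. \qed

\section{Liouville and Brownian spheres}\label{sec-lqg}

\begin{proposition}\label{verify}
Almost surely, the metric of the unit-area $\gamma$-LQG sphere is $d_\gamma$-tame and $(a,b)$-regular, with $a=2-\gamma^2/2$ and $b=\xi(Q-\gamma)$. Moreover $a/b=d_\gamma$.
\end{proposition}

\proof The last assertion follows from $a=\gamma(Q-\gamma)$. We first prove (R1)--(R4) for the whole-plane field $h$, with $z$ in a bounded set. We use only that $B(z,r)$ and $B(z,2r)$ are discs with radii of order $r$, whose boundaries are at distance of order $r$. The argument therefore applies to balls of $\SS$ read in a stereographic chart. All estimates below hold almost surely as $r\to0$, uniformly in $z$.

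\smallskip
\noindent\emph{Circle averages.} For fixed $C$, the supremum of $|h_{r'}(z')-h_r(z)|$ over $|z-z'|\leq Cr$ and $r/C\leq r'\leq Cr$ has a Gaussian tail, uniformly in $z$ and $r$. This follows from scale invariance and Gaussian concentration, and allows us to reduce to dyadic radii and lattice points. The variable $h_r(z)$ has variance $\log(1/r)+O(1)$. For $|z-z'|\leq Cr$ and $r'\leq r$, the variable $h_{r'}(z')-h_r(z)$ has variance at most $\log(r/r')+O(1)$. Union bounds and the Borel--Cantelli lemma give, for every $\theta\in(0,1)$,
\begin{equation}\label{averages}
|h_r(z)|\leq(2+o(1))\log\frac1r,\qquad|h_{r'}(z')-h_r(z)|\leq(4\sqrt\theta+o(1))\log\frac1r,
\end{equation}
the second bound being valid for $|z-z'|\leq Cr$ and $r^{1+\theta}\leq r'\leq r$.

\smallskip
\noindent\emph{Distances.} Apply (F1) to an annulus, and to finitely many rectangles whose crossings must form a circuit in this annulus. By the Borel--Cantelli lemma, for dyadic $r$ and $z\in(r/100)\mathbb Z^2$, the distance across $\{r<|\cdot-z|<2r\}$ is at least $r^{\xi Q+o(1)}e^{\xi h_r(z)}$, and there is a circuit around it of length at most $r^{\xi Q+o(1)}e^{\xi h_r(z)}$.

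Any crossing of $B(z,2r)\backslash B(z,r)$ crosses one of these lattice annuli, with radius of order $r$. Conversely, the circuits of two lattice annuli of the same radius $r$ intersect if their centers are at a distance strictly between $r$ and $2r$. Chains of boundedly many circuits with radius of order $r$ thus provide a path across $B(z,2r)\backslash B(z,r)$ and a Jordan curve around it. This proves (R3), as well as
\begin{equation}\label{lambda}
\lambda(z,r)=r^{\xi Q+o(1)}e^{\xi h_r(z)}.
\end{equation}
Since $Q>2$, properties (R1) and (R2) follow from \eqref{averages} and \eqref{lambda}.

\smallskip
\noindent\emph{Property {\rm(R4)}.} By (R2), it suffices to treat dyadic $r$, dyadic $K\in[r^{-\theta},r^{-2}]$, and lattice points $z$. Choose $n=\lceil\log(1/r)\rceil^2$ disjoint discs of radius $r_1=cr/\log(1/r)$ in $B(z,r)$. By the spatial Markov property of the free field, the restrictions of $h$ to these discs are independent zero-boundary fields plus harmonic functions.

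Call a disc successful if its concentric half contains $K^{a-\ve}$ points, at mutual distances at least $r/K$, where the zero-boundary field has circle average at least $(\gamma-\ve)\log K$ at radius $r/K$. The probability of success tends to $1$ as $r\to0$. Indeed, for a field in the unit disc, (F3) and the countable stability of dimension give a random $u_0>0$ with the following property. The set of points of the half disc whose circle averages exceed $(\gamma-\ve/2)\log(1/u)$ at all radii $u\leq u_0$ has Hausdorff dimension, hence lower box dimension, larger than $a-\ve/2$. It remains to rescale, noting that $r_1/r=K^{o(1)}$.

By independence, no disc is successful with probability at most $2^{-n}$, and this is summable over $r$, $K$ and $z$. On each half disc, the harmonic function differs from the average of $h$ on the boundary of the disc by a quantity whose supremum has a uniform Gaussian tail. Together with \eqref{averages}, this shows that it equals $h_r(z)+o(\log(1/r))$. The points $z_i$ of a successful disc thus satisfy $h_{r/K}(z_i)\geq h_r(z)+(\gamma-2\ve)\log K$. Now (R4) follows from \eqref{lambda}.

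\smallskip
\noindent\emph{Passing to the sphere.} Properties (R1)--(R4) and (F2) are local, and are preserved when a continuous function is added to the field. They hold near every point, and in particular near a point $x$ sampled from $\mu_h$. Under the measure biased by $\mu_h$, the conditional law of the field given $x$ is that of $h+\gamma\log|\cdot-x|^{-1}$ plus a continuous function, by the Cameron--Martin formula. By translation invariance, the properties also hold near the origin for $h+\gamma\log|\cdot|^{-1}$. Then (F4) and compactness show that they hold on the whole LQG sphere.

Finally, the LQG sphere is a compact length space, hence geodesic. An $r$-separated set of diameter at most $R$ gives disjoint balls of radius $r/2$ inside a ball of radius $2R$. Comparing volumes with (F2) proves tameness. \endproof

\begin{theorem}\label{th-lqg}
Let $X$ and $Y$ be unit-area LQG spheres with parameters $\gamma,\gamma'\in(0,2)$, coupled in an arbitrary way. Almost surely, there is an $\alpha$-H\"older homeomorphism from $X$ onto $Y$ for every $\alpha<\min(1,d_\gamma/d_{\gamma'})$, and there is none for $\alpha>\min(1,d_\gamma/d_{\gamma'})$.
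\end{theorem}

\proof Existence follows from Proposition \ref{verify} and Theorem \ref{th-det}. Conversely, an $\alpha$-H\"older surjection forces $d_{\gamma'}\leq d_\gamma/\alpha$, and an $\alpha$-H\"older map with $\alpha>1$ is constant along geodesics. \endproof

Taking $\gamma=\gamma'=\sqrt{8/3}$ and using (F5), we obtain the result announced in the introduction.

\begin{theorem}\label{th-brownian}
Let $X$ and $Y$ be two Brownian spheres, independent or coupled in any other way. Almost surely, for every $\alpha<1$, there is an $\alpha$-H\"older homeomorphism from $X$ onto $Y$.
\end{theorem}

\section*{Appendix}

\proof[Proof of Lemma \ref{parallel}] Fix $o\in F$ and $\ve\in(0,p-1)$. For small $u>0$, let $R_u=\{x\in F:u\leq\rho(x)\leq2u\}$. Winding numbers are computed in the disc, around $o$. By \eqref{light}, loops in $R_u$ of small $D$-diameter have winding number zero.

\smallskip
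\noindent\emph{A short loop.} The set $\{x\in F:\rho(x)=3u/2\}$ separates $o$ from the circle, so each of its neighborhoods contains a loop with nonzero winding number. Since $H$ is rectifiable, this set is covered by $O(1/u)$ sets of diameter $4u$. By tameness, a maximal $u/10$-separated subset of it has $O(u^{-1-\ve})$ points. Join two such points by a geodesic if their distance is at most $u/4$. These geodesics lie in $R_u$, and a loop close enough to the level set is homotopic, away from $o$, to a chain of them. Some chain visiting each point at most once thus has nonzero winding number, and its length is $O(u^{-\ve})$.

Let $\Gamma$ be a shortest loop with nonzero winding number in the compact set $R_u$. It is simple, and we orient it positively. Its length is $O(u^{-\ve})$, and is bounded below as $u\to0$.

\smallskip
\noindent\emph{Ordered rays.} Let $x\in\Gamma$, and let $\wt x$ be the last point of $\Gamma$ on a ray from $x$. The part of the ray between $x$ and $\wt x$ lies in $R_u$ and has length at most $u$. Together with one of the two arcs of $\Gamma$ between $x$ and $\wt x$, it forms a loop with nonzero winding number. By minimality, the other arc has length at most $u$.

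Choose points $x_1,\ldots,x_m$ along $\Gamma$, with gaps of length between $3u$ and $4u$, so that $m=O(u^{-1-\ve})$. The points $\wt x_i$ are in the same cyclic order, with gaps of length at most $6u$. From each $\wt x_i$ starts a ray, of length at most $2u$, that does not return to $\Gamma$. If it meets the ray from an earlier point, we let it follow that ray, and it is still a ray. These rays form disjoint trees in the annulus between $\Gamma$ and the circle, and each tree has one point on the circle. Their feet $y_1,\ldots,y_m$ are therefore in weak cyclic order.

Consecutive feet are joined by a path of length at most $10u$, so they are close in the disc by \eqref{light}. The small signed angles between them add up to one turn, because $\Gamma$ winds once. Together with the cyclic order, this shows that all the positively oriented gaps from $y_i$ to $y_{i+1}$ tend to $0$ with $u$.

\smallskip
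\noindent\emph{The cross-cut.} Choose distinct feet $y_i,y_j\in I$ close to the two ends of $I$. Let $e$ consist of the two corresponding rays and the arc of $\Gamma$ from $\wt x_i$ to $\wt x_j$. It is a rectifiable cross-cut. It can be divided into at most $m$ consecutive pieces of length at most $10u$, indexed by $l=i,\ldots,j-1$, the piece $l$ being within distance $10u$ of $\pi_F(y_l)$.

Consider a subdivision of $e$. The increments inside a given piece add up to at most $10u$. There are at most $m$ increments that go from a piece $l$ to a later piece $l'$, and each is at most $D(\pi_F(y_l),\pi_F(y_{l'}))+20u$. Since the $y_l$ are ordered in $I$, Minkowski's inequality gives
$$\|e\|_p\leq\|\pi_{F|I}\|_p+Cu\,m^{1/p}\leq\|\pi_{F|I}\|_p+Cu^{1-(1+\ve)/p}.$$
The last term tends to $0$ with $u$, which completes the proof. \endproof

\end{document}
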